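\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\p}{\partial}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Div}{\operatorname{div}}
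\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{Int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}

\title[Cracks and cavities in the SDRI model]{Structure of cracks and cavities for minimizers of the planar SDRI model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minimizers of the planar model for Stress-Driven Rearrangement Instabilities are studied inside the container, for isotropic linear elasticity and elliptic anisotropic surface tension. No graph, star-shapedness or connectedness condition is imposed.

It is shown that every crack and every cavity is bounded by $C^{1,1}$ arcs, except at a locally finite set of tips. There are no corners and no junctions. At a tip the two faces have a common tangent, which is a critical direction of the surface tension, and the stress has a unique blow-up: the pure opening mode, with the intensity prescribed by Griffith's criterion.

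Finally, locally only finitely many components contain a crack or a tip. The only other singularities that are not ruled out form a closed set of zero length, disjoint from all cracks and cavities, at which regular cavities of bounded eccentricity accumulate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A crystal whose lattice does not fit that of its support stores elastic energy. It can release part of this energy by changing shape, at the price of new surface. The grooves, cavities and cracks that arise in this way are known as Stress-Driven Rearrangement Instabilities (SDRI) \cite{AT,Gr}. A basic question about any model for them is which singularities an equilibrium shape can have.

In this paper we study this question for the variational model of Kholmatov and Piovano \cite{KP1}. A free crystal $A$ of prescribed area lies in a container $\Omega\subset\R^2$ adjacent to a substrate. The part of its energy located in $\Omega$ is
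$$
\int_{\Omega\cap\p^*A}\varphi(\nu_A)\,d\cH^1+2\int_{\Omega\cap\p A\setminus\p^*A}\varphi(\nu_A)\,d\cH^1+\int_A\C[e(u)-E_0]:[e(u)-E_0]\,dx,
$$
where $\varphi$ is the surface tension, $u$ the displacement and $E_0$ the mismatch strain. In \cite{KP1} minimizers are found among crystals whose boundary has at most $m$ components. This restriction is removed in \cite{KP2}, where density estimates are also proved; see \cite{CF,KP3} for existence in higher dimensions.

Finer descriptions have been obtained under geometric constraints. For films that are subgraphs \cite{DP,FFLM07} and for a single star-shaped cavity \cite{FFLM11}, the number of cusps and cuts is finite and regularity is known away from them. The situation is similar for the Griffith energy, in which cavities are not allowed. Without topological assumptions the crack is regular outside a set of dimension less than one \cite{FLS}, while the singular points have been classified by Labourie, Lemenant and Nahon \cite{LLN} for connected cracks. For scalar displacements the assumption of connectedness, which goes back to Bonnet \cite{Bo}, was removed in the recent solution of the Mumford--Shah conjecture \cite{De,OA}. The argument of \cite{De} uses that the displacement is harmonic.

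We describe all cracks and cavities of an SDRI minimizer, in vectorial elasticity and without any such assumption. Precise statements are given in Subsection \ref{sub:results}.

\medskip
\noindent\textbf{Main Theorem.} {\it Let $\C$ be isotropic and $\varphi$ elliptic, let $(A,u)$ be a minimizer and set $K:=\Omega\setminus A$.
\begin{itemize}
\item[(a)] Every component of $K$ that is not a single point is isolated from the rest of $K$, and is bounded by $C^{1,1}$ arcs except at tips, where two arcs end with a common tangent.
\item[(b)] At every tip the stress is asymptotic to the pure opening mode, Griffith's criterion holds with equality, and the direction of the tip is critical for $\varphi$.
\item[(c)] A compact subset of $\Omega$ contains finitely many tips, and meets finitely many components that contain a crack or a tip.
\item[(d)] The one-point components of $K$ form a relatively closed $\cH^1$-null set $K^*$. The other components near a point of $K^*$ are $C^{1,1}$ Jordan domains of bounded eccentricity.
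\end{itemize}}
\medskip

Thus the picture predicted by Mumford and Shah holds for the cracks of the SDRI model, with no triple junctions. In particular, there is no cloud of microcracks or pores in front of a tip. We do not prove that $K^*$ is empty. By the theorem, this is equivalent to the local finiteness of the number of all components of $K$, which remains open. We also do not treat points of $\p\Omega$, and we do not exhibit a minimizer with a tip. Our competitors use cavities, so the results do not apply to the Griffith energy.

The proof uses no monotonicity formula for the elastic energy. Its starting point is that material may be removed. By an argument close to the exterior ball condition of \cite{ChL,FFLM07,FFLM11}, each component of $K$ is almost convex; components are also studied one at a time in \cite{La}. This says nothing about the other components, which are the real difficulty. To control them we rewrite the removal of a convex set, by means of Crofton's formula, as an inequality on the space of lines (Proposition \ref{prop:crofton}). It passes to blow-up limits and shows that their components are convex and that their stress vanishes along every segment. The passage to the limit is a form of the concentration property of \cite{DMS,LL}. We deduce that every point of the crystal has good access to its bulk, as in \cite{Da,LLL}, and then that thin ligaments between components do not occur.

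The main step is a rigidity theorem for blow-up limits (Theorem \ref{thm:rigid}): if the stress is not zero and the boundary contains one segment, then the limit of $K$ is a half-line. The vanishing of the whole stress tensor on the segment forces the stress to have Westergaard's form \cite{We} everywhere. A cavity in such a field would make the rotation multivalued, so all components lie on one line. There the opening has a constant sign. Following the idea of Deangelis \cite{De}, we then translate an isolated compact part of the crack, and find that the energy is strictly concave. Collinear minimizers of the scalar problem were classified, by a different argument, by L\'eger \cite{Le}.

The paper is organized as follows. Section \ref{sec:setting} recalls the model and states the results. Section \ref{sec:convex} contains the comparison inequalities and the almost convexity of components. Blow-up limits are studied in Section \ref{sec:blowup}, and the rigidity theorem is proved in Section \ref{sec:rigid}. In Section \ref{sec:reg} we prove the main results. The Appendix collects the facts we use on Crofton's formula, sets of positive reach and plane topology.

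\section{Mathematical setting}\label{sec:setting}

We identify $x=(x_1,x_2)\in\R^2$ with $z=x_1+ix_2$, and write ${\bf e_1},{\bf e_2}$ for the standard basis. We denote by $B_r(x)$ the open disk and set $B_r:=B_r(0)$. For a set $A$, the symbols $|A|$, $\p^*A$ and $A^{(\alpha)}$ stand for its area, its reduced boundary and its set of points of density $\alpha$. Rectifiable sets are understood to have finite $\cH^1$-measure. Closed sets converge in the sense of Kuratowski. A \emph{continuum} is a compact connected set, and a connected set is \emph{nontrivial} if it has more than one point. Segments have positive length. The letters $C$ and $c$ denote positive constants, which may depend on the minimizer and on the compact subset of $\Omega$ in which we work.

\subsection{The model}
The container $\Omega$ and the substrate $S$ are disjoint, bounded, connected Lipschitz open sets, and $\Sigma:=\p\Omega\cap\p S$ is a Lipschitz $1$-manifold. The class $\mathcal C$ of \cite{KP1} consists of the pairs $(A,u)$ such that $A\subset\cl\Omega$ has rectifiable boundary and
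$$
u\in GSBD^2(\Int(A\cup S\cup\Sigma);\R^2)\cap H^1_{\rm loc}(\Int(A)\cup S;\R^2).
$$
Their energy is
\begin{align*}
\cF(A,u):={}&\int_{\Omega\cap\p^*A}\varphi(\nu_A)\,d\cH^1+2\int_{\Omega\cap(A^{(0)}\cup A^{(1)})\cap\p A}\varphi(\nu_A)\,d\cH^1\\
&+\int_{\Sigma\cap A^{(0)}\cap\p A}(\varphi(\nu_\Sigma)+\beta)\,d\cH^1+\int_{\Sigma\cap\p^*A\setminus J_u}\beta\,d\cH^1+\int_{J_u}\varphi(\nu_\Sigma)\,d\cH^1\\
&+\int_{A\cup S}\C(x)[e(u)-E_0]:[e(u)-E_0]\,dx.
\end{align*}
Here $e(u)$ is the symmetric gradient, $J_u\subset\Sigma$ is the jump set, $E_0=e(u_0)$ in $\Omega$ for some $u_0\in H^1(\Omega;\R^2)$, and $E_0=0$ in $S$. We assume throughout:
\begin{itemize}
\item[(H1)] $\varphi$ is a norm, and $h(\theta):=\varphi(\cos\theta,\sin\theta)$ is of class $C^2$ with $h+h''>0$;
\item[(H2)] $\beta\in L^\infty(\Sigma)$ and $|\beta|\le\varphi(\nu_\Sigma)$;
\item[(H3)] $\C(\cdot)$ is bounded and uniformly positive definite, and in $\Omega$ it is the constant tensor $\C M=2\mu M+\lambda(\tr M)I$, with $\mu>0$ and $\lambda+\mu>0$.
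\end{itemize}
We set $\kappa:=(\lambda+3\mu)/(\lambda+\mu)>1$. We use the following known result.

\begin{theorem}[{\cite[Theorem 2.6]{KP1}, \cite{KP2}}]\label{thm:known}
For $\mathtt v\in(0,|\Omega|)$ the problem
\begin{equation}\label{CP}
\min\{\cF(A,u):\ (A,u)\in\mathcal C,\ |A|=\mathtt v\}\tag{CP}
\end{equation}
has a solution. There is $\Lambda>0$ such that every solution minimizes $\cF(A,u)+\Lambda\big||A|-\mathtt v\big|$ in $\mathcal C$. After a change on a Lebesgue-null set, every solution becomes a solution for which $A$ is open and
\begin{equation}\label{eq:KPdens}
\cH^1(\p A\cap B_r(x))\ge cr\qquad\text{for $x\in\Omega\cap\p A$ and $r\le c\dist(x,\p\Omega)$.}
\end{equation}
\end{theorem}

From now on $(A,u)$ is a fixed solution normalized in this way. We replace $u$ by $u-u_0$ in $\Omega$ and set
$$
K:=\Omega\setminus A,\qquad D:=\Omega\setminus K,\qquad \sigma:=\chi_D\,\C e(u),\qquad W(\sigma):=\C^{-1}\sigma:\sigma .
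$$
So $K$ is the union of the cavities and the cracks, and $\sigma$ is the stress. The boundary $\p K$ is taken relative to $\Omega$.

\subsection{Main results}\label{sub:results}

\begin{definition}\label{def:points}
Let $x\in\p K$. Suppose that, in suitable orthonormal coordinates centered at $x$, the set $K$ coincides near $x$ with one of the sets below, where $f_-\le f_+$ and $f_\pm(0)=f_\pm'(0)=0$. We call $x$
\begin{itemize}
\item[--] a \emph{one-sided point} in the case $\{x_2\le f_+(x_1)\}$ with $f_+\in C^{1,1}$;
\item[--] a \emph{crack point} in the case $\{f_-(x_1)\le x_2\le f_+(x_1)\}$ with $f_\pm\in C^{1,1}$;
\item[--] a \emph{tip} in the case $\{x_1\le0,\ f_-(x_1)\le x_2\le f_+(x_1)\}$, with $f_\pm$ of class $C^1$ for $x_1\le0$ and locally $C^{1,1}$ for $x_1<0$.
\end{itemize}
\end{definition}

Tips include both the ends of cracks and the cusps of cavities.

\begin{theorem}[\textbf{Regularity}]\label{thm:reg}
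Every point of $\p K$ that belongs to a nontrivial component of $K$ is a one-sided point, a crack point or a tip.
\end{theorem}

To a holomorphic function $s$ with real part $P$ we associate the Westergaard stress
\begin{equation}\label{eq:west}
\sigma[s]:=\begin{pmatrix}P+x_2\p_2P&-x_2\p_1P\\-x_2\p_1P&P-x_2\p_2P\end{pmatrix}.
\end{equation}
The field $\sigma[\sk(2\pi z)^{-1/2}]$ is the opening mode with stress intensity factor $\sk$.

\begin{theorem}[\textbf{Stress at a tip}]\label{thm:tip}
Let $x$ be a tip. In the coordinates of Definition \ref{def:points} there is $\sk\in\R$ such that
$$
\sqrt r\,\sigma(r\,\cdot)\to\sigma[\sk(2\pi z)^{-1/2}]\qquad\text{as $r\to0$,}
$$
in $L^2_{\rm loc}(\R^2)$ and locally uniformly outside $(-\infty,0]\times\{0\}$. Moreover,
\begin{equation}\label{eq:griffith}
\frac{\kappa+1}{8\mu}\,\sk^2=\varphi({\bf e_2}),\qquad\p_1\varphi({\bf e_2})=0 .
\end{equation}
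\end{theorem}

The model does not forbid interpenetration, so the sign of $\sk$ is not prescribed. The \emph{width} of a set is the least width of a strip containing it.

\begin{theorem}[\textbf{Finiteness}]\label{thm:fin}
Let $F\subset\Omega$ be compact. There is $\delta>0$ such that all but finitely many of the nontrivial components of $K$ meeting $F$ are closures of $C^{1,1}$ Jordan domains whose width is at least $\delta$ times their diameter. The set $F$ contains finitely many tips. The union $K^*$ of the one-point components of $K$ is closed in $\Omega$, and $\cH^1(K^*)=0$.
\end{theorem}

\section{Convexity}\label{sec:convex}

In this section we derive the consequences of removing material from the crystal. We first localize the problem. A \emph{competitor} is a pair $(K',u')$ that agrees with $(K,u)$ outside a compact subset of $\Omega$, such that $K'$ is closed in $\Omega$, $\p K'$ is rectifiable, and $u'\in H^1_{\rm loc}(D';\R^2)$ has square integrable strain in $D':=\Omega\setminus K'$. Let $\chi^\pm_{D'}$ be the one-sided traces of $\chi_{D'}$ on $\p K'$, and set
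$$
\fm_{K'}:=(\chi_{D'}^++\chi_{D'}^-)\,\varphi(\nu)\,\cH^1\llcorner\p K',\qquad\cG(K',u'):=\fm_{K'}(\Omega)+\int_{D'}\C e(u'):e(u')\,dx .
$$
We write $\fm:=\fm_K$.

\begin{proposition}[\textbf{Local minimality}]\label{prop:min}
We have $\cH^1(\p K\cap D^{(0)})=0$, and every competitor satisfies
\begin{equation}\label{eq:min}
\cG(K,u)\le\cG(K',u')+\Lambda|K\Delta K'| .
\end{equation}
\end{proposition}

\begin{proof}
A competitor defines an element of $\mathcal C$. Up to a constant, its energy is $\cG(K',u')+2\int_{Z}\varphi(\nu)\,d\cH^1$, where $Z:=\p K'\cap D'^{(0)}$. Fix $\epsilon>0$. Almost every point of $Z$ is the center of arbitrarily small disks $B$, of radius $r$, with $\cH^1(\cl{D'}\cap\p B)\le\epsilon r$ and $\cH^1(Z\cap B)\ge r$. By Vitali's theorem, finitely many such closed disks, disjoint and of radii less than $\epsilon$, cover $Z$ up to a set of length $\epsilon$. Adding them to $K'$ reduces the integral over $Z$ to $O(\epsilon)$, and increases $\cG$ and the area of $K'$ by at most $O(\epsilon)$. Hence Theorem \ref{thm:known} gives
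$$
\cG(K,u)+2\int_{\p K\cap D^{(0)}}\varphi(\nu)\,d\cH^1\le\cG(K',u')+\Lambda|K\Delta K'| .
$$
This proves \eqref{eq:min}, and the choice $(K',u')=(K,u)$ proves the first assertion.
\end{proof}

In the rest of the paper only Proposition \ref{prop:min} and \eqref{eq:KPdens} are used.

\begin{lemma}\label{lem:excision}
Let $G\subset\subset\Omega$ be an open set which is Lipschitz near each point of $\p G\cap D$, with $\cH^1(\p G\cap D)<\infty$. Set $U:=G\cap D$. Then
\begin{equation}\label{eq:exc}
\int_GW(\sigma)\,dx+\int_{\p K}(\chi_U^++\chi_U^-)\varphi(\nu)\,d\cH^1\le\int_{\p G\cap D}\varphi(\nu_G)\,d\cH^1+\Lambda|U| .
\end{equation}
The second integral is at least $\fm(G)$, and at least $\int_{K\cap\p^*U}\varphi(\nu_U)\,d\cH^1$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:min} with $K'=K\cup\cl G$ and $u'=u$. On $\p K$ we have $\chi_{D'}^\pm=\chi_D^\pm-\chi_U^\pm$, and on $\p G\cap D$ exactly one trace of $\chi_{D'}$ equals $1$. For the last assertion note that $\chi_U=\chi_D$ in $G$ and that $K\cap\p^*U\subset\p K$.
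\end{proof}

Taking $G=B_r(x)$ and recalling \eqref{eq:KPdens}, we find that for small $r$, locally uniformly in $x\in\Omega$,
\begin{equation}\label{eq:dens}
\begin{gathered}
\int_{B_r(x)}W(\sigma)\,dx+\fm(B_r(x))\le Cr,\\
\fm(B_r(x))\ge cr\quad\text{if $x\in\p K$},\qquad|D\cap B_r(x)|\ge cr^2\quad\text{if $x\in\cl D$.}
\end{gathered}
\end{equation}
For the last bound, note that $v(r):=|D\cap B_r(x)|$ is positive and satisfies $c\sqrt v\le v'+\Lambda v$, by \eqref{eq:exc} and the isoperimetric inequality. Variations of $u$ show that $\Div\sigma=0$ in $\Omega$. In particular $u$ solves the Lam\'e system in $D$. With $d:=\dist(\cdot,\R^2\setminus D)$, interior estimates and \eqref{eq:dens} give, locally in $\Omega$,
\begin{equation}\label{eq:interior}
|e(u)|+d\,|\nabla^2u|\le Cd^{-1/2}.
\end{equation}

Next we express \eqref{eq:exc} in terms of lines. We denote by $\cL(X)$ the set of lines meeting $X$, and by $\omega$ the measure on lines for which Crofton's formula \eqref{eq:crofton} holds.

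\begin{proposition}[\textbf{Line inequality}]\label{prop:crofton}
Let $G\subset\subset\Omega$ be open and convex. Let $n(\ell)$ be the number of components of $\ell\cap D$ whose closure lies in $G$. Then
\begin{equation}\label{eq:lines}
\int_GW(\sigma)\,dx+2\int n\,d\omega\le2\,\omega\big(\cL(G)\setminus\cL(K\cap G)\big)+\Lambda|G| .
\end{equation}
\end{proposition}

\begin{proof}
Almost every $\ell\in\cL(G)$ meets $\p K$ in a finite set. Let $m(\ell)$ be the number of endpoints of components of $\ell\cap D$ that lie in $G$, counted with multiplicity. Let $j(\ell)\in\{0,1,2\}$ be the number of endpoints of the chord $\ell\cap G$ that lie in $D$. By \eqref{eq:crofton} and the slicing of traces \cite[Theorem 3.108]{AFP},
$$
\fm(G)=\int m\,d\omega,\qquad\int_{\p G\cap D}\varphi(\nu_G)\,d\cH^1=\int j\,d\omega .
$$
If the chord meets $K$, then $m\ge2n+j$. Otherwise $m=n=0$ and $j\le2$. Inserting this in \eqref{eq:exc} gives \eqref{eq:lines}.
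\end{proof}

Set $\rho:=\min(h+h'')/(4\Lambda)$. Until the end of Section \ref{sec:rigid} we fix an open disk $B_0\subset\subset\Omega$ of diameter less than $\rho$. We call \emph{pieces} the components of $K\cap\cl{B_0}$.

\begin{proposition}[\textbf{Almost convexity}]\label{prop:reach}
Every piece has reach at least $\rho$.
\end{proposition}

\begin{proof}
Suppose that a point $p$ at distance $r<\rho$ from a piece $\Gamma$ has two nearest points $a\ne b$ in $\Gamma$. The chord $(a,b)$ divides a component of $(\R^2\cup\{\infty\})\setminus\Gamma$ into two domains, by (P4) of the Appendix. Each of them contains one of the two circular segments into which the chord divides $B_r(p)$. Let $G_0$ be one of these domains not containing $\infty$, and let $Z\subset G_0$ be its circular segment. Since $\p G_0\subset\Gamma\cup[a,b]$, we have $G_0\subset B_0$.

Let $B':=B_\rho(o)$ be the disk with $a,b\in\p B'$ whose center lies on the side of the chord opposite to $Z$. Set $G:=G_0\setminus\cl{B'}$ and $U:=G\cap D$. Near each point of $\p G\cap D$ the set $G$ is the exterior of $B'$. The field $\xi:=\nabla\varphi(\cdot-o)$ satisfies $\xi\cdot\nu\le\varphi(\nu)$ for every $\nu$, and $\xi\cdot\nu_G=-\varphi(\nu_G)$ on $\p G\cap D$. In $G$ we have $|x-o|\le2\rho$, so that $\Div\xi=(h+h'')/|x-o|\ge2\Lambda$. By the divergence theorem and \eqref{eq:exc},
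$$
2\Lambda|U|\le\int_{K\cap\p^*U}\varphi(\nu_U)\,d\cH^1-\int_{\p G\cap D}\varphi(\nu_G)\,d\cH^1\le\Lambda|U| .
$$
Hence $G\subset K$. As $r<\rho$, the crescent $Z\setminus\cl{B'}\subset G$ is nonempty. It is connected and has $a$ in its closure, so it is contained in $\Gamma$. This contradicts $B_r(p)\cap\Gamma=\emptyset$.
\end{proof}

By \eqref{eq:almostconvex}, a limit of pieces magnified by factors tending to infinity is convex. We now show that nothing else comes close to a flat portion of a piece. For a segment $I$, let $R(I,\delta)$ be the closed rhombus with one diagonal equal to $I$ and the other of length $2\delta$.

\begin{lemma}\label{lem:isolation}
Let $\Gamma_k$ be pieces, and let the points $z_k\in\p K\setminus\Gamma_k$ lie in a compact subset of $B_0$. If $t_k:=\dist(z_k,\Gamma_k)\to0$, then no limit of $(\Gamma_k-z_k)/t_k$ contains a line.
\end{lemma}

\begin{proof}
Suppose otherwise, and rescale so that $z_k=0$ and $t_k=1$; the constant $\Lambda$ then becomes infinitesimal. The limit is convex and has distance $1$ from the origin, so we may assume that it contains $\{x_2=-1\}$. Fix $L\ge10$ and $I:=[-L,L]\times\{-1\}$. Let $G$ be the open $\frac1L$-neighborhood of $R(I,3)$, which contains $B_1$. Choose $a_k,b_k\in\Gamma_k$ tending to the endpoints of $I$. By \eqref{eq:almostconvex}, the projection $M_k$ of $[a_k,b_k]$ onto $\Gamma_k$ lies in $G$ for large $k$. It is a continuum containing $a_k$ and $b_k$, so it meets every line that meets $[a_k,b_k]$. Hence \eqref{eq:lines} and \eqref{eq:rhombus} give
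\begin{equation}\label{eq:isol}
\int n\,d\omega\le\frac CL+o(1).
\end{equation}

Consider a line $\ell\in\cL(B_1)$ making an angle of at least $\pi/4$ with $I$. It meets $M_k$. Let $m$ be the number of endpoints of components of $\ell\cap D$ that lie in $B_1$. At most two of these components are not counted by $n$, so $n\ge m/2-2$. If $m\ge1$, then also $n\ge1$, because a segment from a point of $K\cap B_1$ to $M_k$ cannot lie in $K$. Thus $n\ge m/6$. The integral of $m$ over these lines is at least $c\,\fm(B_1)$, which is bounded below by \eqref{eq:dens}. This contradicts \eqref{eq:isol} for large $L$.
\end{proof}

\section{Blow-up limits}\label{sec:blowup}

Let the points $z_k$ lie in a compact subset of $B_0$, let $r_k\to0$, and set
$$
K_k:=\frac{K-z_k}{r_k},\qquad u_k:=r_k^{-1/2}u(z_k+r_k\,\cdot).
$$
Let $D_k,\sigma_k,\fm_k$ be the corresponding objects. Rescaled pieces are again called pieces. The pair $(K_k,u_k)$ satisfies \eqref{eq:min} with $\Lambda r_k$ in place of $\Lambda$, and \eqref{eq:dens} with the same constants. Along a subsequence,
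$$
K_k\to K_\infty,\qquad\p K_k\to N,\qquad\fm_k\overset*\rightharpoonup\fm_\infty,\qquad\sigma_k\rightharpoonup\sigma_\infty\ \text{ in $L^2_{\rm loc}$}.
$$
We call $(K_\infty,\sigma_\infty)$ a \emph{blow-up limit}, and set $D_\infty:=\R^2\setminus K_\infty$.

By \eqref{eq:dens}, $\fm_\infty$ is comparable to $\cH^1\llcorner N$, and $cr\le\cH^1(N\cap B_r(x))\le Cr$ for $x\in N$ and $r>0$. A compact connected subset of $\R^2\setminus N$ lies in $K_k$ for all large $k$, or in $D_k$ for all large $k$. So $\chi_{D_k}\to\chi_{D_\infty}$ a.e., and $|D_\infty\cap B_r(x)|\ge cr^2$ for $x\in N\cup D_\infty$. It follows that $N=\p K_\infty$. On each component of $D_\infty$, the functions $u_k$ converge smoothly after subtraction of suitable rigid displacements. Hence $\sigma_k\to\sigma_\infty$ in $L^1_{\rm loc}$, and
\begin{equation}\label{eq:limit}
\sigma_\infty=0\ \text{ a.e.\ in $K_\infty$},\qquad\Div\sigma_\infty=0\ \text{ in $\R^2$},\qquad\int_{B_r(x)}|\sigma_\infty|^2\,dx\le Cr .
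\end{equation}
Given $x\in\R^2$ and $t_j\to0$, we can rescale $(K_{k_j},u_{k_j})$ once more, with center $x$ and radius $t_j$. If $k_j\to\infty$ fast enough, a subsequence converges to a blow-up limit which is also a limit of $\big((K_\infty-x)/t_j,\sqrt{t_j}\,\sigma_\infty(x+t_j\,\cdot)\big)$. We call it a \emph{second blow-up} at $x$.

We do not need to know that blow-up limits are minimizers. All comparisons are made with $(K_k,u_k)$.

\begin{lemma}\label{lem:heal}
Suppose that $\sigma_\infty=0$ and that $K_\infty$ is a nonempty subset of a line. Let $a_k^\pm$ be rigid displacements such that $u_k-a_k^\pm\to0$ in the two open half-planes. Then no subsequence of $a_k^+-a_k^-$ tends to zero.
\end{lemma}

\begin{proof}
Assume that $0\in K_\infty\subset\{x_2=0\}$ and $a_k^+-a_k^-\to0$. Let $G:=(-1,1)\times(-2\delta,2\delta)$. Remove $K_k\cap G$ from $K_k$ and add the two vertical sides of $G$. In $G$ use the displacement $a_k^++\zeta(x_2)(u_k-a_k^+)$, where $\zeta=0$ on $[-\delta,\delta]$ and $\zeta=1$ near $\pm2\delta$. Its elastic energy in $G$ tends to zero. So \eqref{eq:min} gives $\fm_k(G)\le C\delta+o(1)$. On the other hand, $\fm_k(G)\ge\fm_k(B_1)\ge c$ for large $k$. This is a contradiction for small $\delta$.
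\end{proof}

The next lemma says that a curve in $K_\infty$ cannot be the limit of a dashed curve.

\begin{lemma}\label{lem:hit}
Let $M\subset K_\infty$ be compact and rectifiable, and let $O$ be bounded and open. Then $\omega\big(\cL(M\cap O)\setminus\cL(K_k\cap O)\big)\to0$.
\end{lemma}

\begin{proof}
Let $g_k$ be the characteristic function of the set of lines missing $K_k\cap O$, and let $g$ be the weak* limit of a subsequence. We must show that $g=0$ a.e.\ on $\cL(M\cap O)$. This is clear on $\cL(O\cap\Int K_\infty)$.

At $\cH^1$-a.e.\ $x\in M\cap N\cap O$ we have $\int_{B_r(x)}|\sigma_\infty|^2=o(r)$, the set $M$ has an approximate tangent line $T_x$, and $N\setminus M$ has density zero. By the lower density bound, $N\cap B_r(x)$ then lies within distance $o(r)$ of $T_x$. On each side of $T_x$, small cones with vertex $x$ therefore lie in $\Int K_\infty$ or in $D_\infty$. If the first case occurs on some side, every line through $x$ other than $T_x$ meets $O\cap\Int K_\infty$. Let $M'$ be the set of points $x$ at which the second case occurs on both sides.

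{\it Step 1.} We claim that for $x\in M'$
\begin{equation}\label{eq:hit}
\lim_{r\to0}\frac1r\int_{\cL(B_r(x))}g\,d\omega=0 .
\end{equation}
Otherwise there is a second blow-up at $x$, whose sequence we again denote by $(K_k,u_k)$, with the following properties. It satisfies the assumptions of Lemma \ref{lem:heal} with the line $\{x_2=0\}$. Moreover, there are sets $\cL_k\subset\cL(B_1)$ with $\omega(\cL_k)\ge c$ whose lines miss $K_k\cap B_R$, for every fixed $R$ and large $k$. We may discard the nearly horizontal lines from $\cL_k$.

Let $\ell\in\cL_k$ have direction $\xi_\ell$. The increment of $u_k\cdot\xi_\ell$ along $\ell$ between the heights $-1$ and $1$ is the integral of $e(u_k)\xi_\ell\cdot\xi_\ell$. For $b_k:=a_k^+-a_k^-$, the function $b_k\cdot\xi_\ell$ is constant on $\ell$. Since $\sigma_k\to0$ in $L^1_{\rm loc}$, we obtain
$$
\int_{\cL_k}|b_k\cdot\xi_\ell|\,d\omega(\ell)\to0 .
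$$
For a nonzero rigid displacement $b$, the function $\ell\mapsto b\cdot\xi_\ell$ is analytic and not identically zero. Hence, by compactness, $\int_{\cL_k}|b\cdot\xi_\ell|\,d\omega\ge c\|b\|$ for all rigid $b$. Therefore $b_k\to0$, contradicting Lemma \ref{lem:heal}.

{\it Step 2.} By \eqref{eq:hit} and the theorems of Fatou and Fubini, for a.e.\ direction the following holds at $\cH^1$-a.e.\ $x\in M'$: the averages of $g$ over the lines of this direction meeting $B_r(x)$ have lower limit zero as $r\to0$. The lines of this direction through the exceptional points form a null set. Lebesgue's differentiation theorem now gives $g=0$ a.e.\ on $\cL(M')$.
\end{proof}

\begin{proposition}[\textbf{Line inequality in the limit}]\label{prop:limlines}
Let $G$ be compact and convex, and let $M\subset K_\infty\cap G$ be compact and rectifiable. Let $\cL_2(M)$ be the set of lines containing a point of $D_\infty$ between two points of $M$. Then
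\begin{equation}\label{eq:limlines}
\limsup_{k\to\infty}\int_GW(\sigma_k)\,dx+2\,\omega(\cL_2(M))\le2\,\omega\big(\cL(G)\setminus\cL(M)\big).
\end{equation}
In particular, for every segment $I\subset K_\infty$,
\begin{equation}\label{eq:layer}
\int_{R(I,\delta)}W(\sigma_\infty)\,dx\le\limsup_{k\to\infty}\int_{R(I,\delta)}W(\sigma_k)\,dx\le\frac{C\delta^2}{\cH^1(I)} .
\end{equation}
\end{proposition}

\begin{proof}
Pass to a subsequence realizing the upper limit, and apply Lemma \ref{lem:hit} to a countable basis of disks. Along a further subsequence, for a.e.\ $\ell$, every point of $\ell\cap M$ is a limit of points of $\ell\cap K_k$. Write \eqref{eq:lines} for $K_k$ in the open $\epsilon$-neighborhood of $G$. For a.e.\ $\ell\in\cL_2(M)$ we have $n(\ell)\ge1$ when $k$ is large. Letting $k\to\infty$ by Fatou's lemma, and then $\epsilon\to0$, we get \eqref{eq:limlines}. The choice $M=I$ and \eqref{eq:rhombus} give \eqref{eq:layer}.
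\end{proof}

\begin{proposition}[\textbf{Components of the limit}]\label{prop:comp}
The components of $K_\infty$ are convex, and at most two of them are unbounded. If there are two unbounded components, then every ray in one is opposite in direction to every ray in the other, and $\sigma_\infty\in L^2(\R^2)$.
\end{proposition}

\begin{proof}
{\it Step 1.} Let $B$ be a closed disk and $\Gamma$ a component of $K_\infty\cap B$. We show that $\Gamma$ equals its convex hull $G$. This is clear if $G$ has empty interior. Otherwise let $M$ be the boundary of the unbounded component of $\R^2\setminus\Gamma$. It is a continuum contained in $N\cup\p B$, hence rectifiable, and its convex hull is $G$. So $\cL(G)=\cL(M)$, and \eqref{eq:limlines} gives $\omega(\cL_2(M))=0$.

Suppose that $p\in D_\infty\cap\Int G$. The directions from $p$ to the points of $M$ form a connected set contained in no closed half-circle. Hence an interval of lines through $p$ belongs to $\cL_2(M)$. Such points $p$ form an open set, so $\omega(\cL_2(M))>0$, a contradiction. Thus $G\subset K_\infty$ and $\Gamma=G$.

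For $x\in K_\infty$ let $Y_x$ be the union of all continua in $K_\infty$ containing $x$. We have shown that $Y_x$ is convex. Its closure is a convex subset of $K_\infty$, so $Y_x$ is closed. The sets $Y_x$ form a partition of $K_\infty$, and the bounded ones are components by (P1).

{\it Step 2.} Suppose that two different sets of the partition contain rays $p_j+[0,\infty)\tau_j$, $j=1,2$, where $|\tau_j|=1$. Let $M$ be the union of their initial segments of length $L$, and $G$ its convex hull. A line in $\cL(G)\setminus\cL(M)$ separates the two segments, so it meets $[p_1,p_2]$. A line meeting both segments belongs to $\cL_2(M)$. By \eqref{eq:limlines}, the measure of the set of lines meeting both segments is at most $C|p_1-p_2|$ for every $L$. This forces $\tau_1=-\tau_2$. So at most two sets $Y_x$ are unbounded, and these are components as well.

Finally, fix $t>0$ and let $I$ join the far endpoints of the two segments. For some $\delta$ independent of $L$, the rhombus $R(I,\delta)$ contains $B_t$ when $L$ is large. Replace $G$ by the convex hull of $G\cup R(I,\delta)$. The new lines meet $R(I,\delta)$ and miss $I$, so their measure tends to zero as $L\to\infty$. Hence $\int_{B_t}W(\sigma_\infty)\,dx\le C|p_1-p_2|$ for every $t$.
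\end{proof}

\begin{lemma}\label{lem:remove}
There is no bounded component of $K_\infty$ in a neighborhood of which $\sigma_\infty=\C e(v)$ a.e.\ for a smooth displacement $v$.
\end{lemma}

\begin{proof}
Suppose that $Y$ is such a component; we may take the neighborhood convex. By (P1) it contains the closure of a Jordan domain $O\supset Y$ with $\p O\subset D_\infty$. Near $\p O$ we have $u_k-a_k\to v$ smoothly, for some rigid displacements $a_k$. Remove $K_k\cap O$ from $K_k$, and use in $O$ the displacement $v+a_k$, interpolated with $u_k$ near $\p O$. By \eqref{eq:min},
$$
\fm_k(O)+\int_OW(\sigma_k)\,dx\le\int_OW(\sigma_\infty)\,dx+o(1).
$$
By lower semicontinuity $\fm_\infty(O)=0$. This is impossible, since $\p Y\subset N\cap O$.
\end{proof}

\begin{corollary}\label{cor:dich}
If $K_\infty$ contains a line, then $\sigma_\infty=0$ and $K_\infty$ is convex. Otherwise $D_\infty$ is connected.
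\end{corollary}

\begin{proof}
In the first case $\sigma_\infty=0$ by \eqref{eq:layer}. The component of the line is then the only one, by Proposition \ref{prop:comp} and Lemma \ref{lem:remove}. In the second case no component of $K_\infty$ separates the plane. The closures in the sphere of the unbounded components meet only at $\infty$. We conclude by (P2) and (P3).
\end{proof}

We can now control the full gradient of the original displacement.

\begin{proposition}[\textbf{Access to the bulk}]\label{prop:access}
Let $F\subset B_0$ be compact. There are $C,r_1>0$ such that every $p\in F\cap D$ satisfies
\begin{equation}\label{eq:grad}
|\nabla u(p)|\le Cd(p)^{-1/2},
\end{equation}
and for every $r\le r_1$ there is $p'\in D$ with $d(p')\ge r$, $|p-p'|\le Cr$ and $|u(p)-u(p')|\le C\sqrt r$.
\end{proposition}

\begin{proof}
Let $F'\subset B_0$ be a compact neighborhood of $F$. We claim that there is $L$ with the following property. Every $p\in F'\cap D$ with $d(p)\le1/L$ can be joined to a point where $d=2d(p)$ by a path of length at most $Ld(p)$ on which $d\ge d(p)/L$.

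If not, take counterexamples $p_k$ for $L=k$, and blow up with centers $p_k$ and radii $d(p_k)$. Then $B_1\subset D_\infty$. To reach a contradiction it suffices to find a disk of radius $3$ in the component of $D_\infty$ containing $0$. By Corollary \ref{cor:dich}, this component is a half-plane or all of $D_\infty$. In the second case the disk exists because $|D_\infty\cap B_R|\ge cR^2$, while $|\{\dist(\cdot,N)\le3\}\cap B_R|\le CR$ for large $R$.

Starting from $p\in F$, we iterate the claim until $d\ge r_1$, where $r_1$ is so small that the paths stay in $F'$. By \eqref{eq:interior}, along the $j$-th path $\nabla u$ changes by at most $C(2^jd(p))^{-1/2}$. Since $\nabla u$ is bounded on $F'\cap\{d\ge r_1\}$, we get \eqref{eq:grad}, and also $|\nabla u|\le C(2^jd(p))^{-1/2}$ on the $j$-th path. So $u$ changes by at most $C(2^jd(p))^{1/2}$ along it. We take for $p'$ the first point of the iteration with $d\ge r$.
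\end{proof}

\begin{proposition}[\textbf{Absence of thin ligaments}]\label{prop:ligament}
Let $x$ be in the relative interior of a segment contained in $K_\infty$. Then there is $t>0$ such that $K_k\cap B_t(x)$ lies in a single piece for all large $k$. Moreover, if pieces $\Gamma_k$ converge to a nontrivial set $\Gamma_\infty$, then $\Gamma_\infty$ is a component of $K_\infty$.
\end{proposition}

\begin{proof}
If the first assertion fails, a second blow-up at $x$ gives a sequence for which $K_\infty\supset\{x_2=0\}$ and $K_k\cap B_1$ meets two pieces for every $k$. By Corollary \ref{cor:dich}, $K_\infty$ is convex and $\sigma_\infty=0$.

{\it Step 1: there are pieces $\Gamma_k$ whose limit contains $K_\infty\cap B_3$.} If $K_\infty$ has interior points, we take the piece containing a fixed one. Otherwise $K_\infty=\{x_2=0\}$. By \eqref{eq:grad}, along a subsequence and up to constants $c_k^\pm\in\R^2$, the functions $u_k$ converge in each half-plane to a rigid displacement with gradient at most $C|x_2|^{-1/2}$. This gradient is zero, so we may assume that $u_k-c_k^\pm\to0$. By Lemma \ref{lem:heal}, $|c_k^+-c_k^-|\ge3\delta$ for some $\delta>0$ and all large $k$.

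Apply Proposition \ref{prop:access} to $p\in D_k\cap\cl{B_4}$, with a small fixed rescaled radius $r$. For large $k$ the point $p'$ has distance at least $r/2$ from the line. So $u_k(p)$ is within $\delta$ of $c_k^+$ or of $c_k^-$. As $u_k$ is continuous in $D_k$, the set $K_k$ separates ${\bf e_2}$ from $-{\bf e_2}$ in $\cl{B_4}$. By (P2), so does a component of $K_k\cap\cl{B_4}$. This component meets each segment $\{x_1\}\times[-1,1]$ with $|x_1|\le3$, and we let $\Gamma_k$ be the piece containing it.

{\it Step 2.} Join a point of $K_k\cap B_1\setminus\Gamma_k$ to a nearest point of $\Gamma_k$. This segment has infinitesimal length and does not lie in $K_k$. So it contains a point $y_k\in\p K_k\setminus\Gamma_k$, and $t_k:=\dist(y_k,\Gamma_k)\to0$. Let $y_k'\in\Gamma_k$ be nearest to $y_k$. By Step 1 there are $p_k^\pm\in\Gamma_k$ with $p_k^\pm-y_k'\to\pm{\bf e_1}$. Since $\Gamma_k$ has reach at least $\rho/r_k$, \eqref{eq:almostconvex} gives, for each $\theta>0$,
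$$
\dist\big(y_k'+\theta t_k(p_k^\pm-y_k'),\Gamma_k\big)\le C\theta t_kr_k=o(t_k).
$$
Thus every limit of $(\Gamma_k-y_k)/t_k$ contains a line. This contradicts Lemma \ref{lem:isolation} and proves the first assertion.

{\it Step 3.} Let $\Gamma_\infty$ be as in the second assertion. It is convex, so it lies in a component $Y$ of $K_\infty$, which is also convex. Suppose that $y\in Y\setminus\Gamma_\infty$. Take $y'$ in the relative interior of $\Gamma_\infty$, and let $x$ be the last point of $\Gamma_\infty$ on $[y',y]$. Whether or not $x=y'$, the first assertion applies at $x$. The single piece must be $\Gamma_k$, so $K_\infty=\Gamma_\infty$ near $x$. This contradicts the choice of $x$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

In this section we use the isotropy of $\C$ for the first time.

\begin{theorem}[\textbf{Rigidity of blow-up limits}]\label{thm:rigid}
Suppose that $\p K_\infty$ contains a segment and that $\sigma_\infty\ne0$. Then, in suitable orthonormal coordinates, $K_\infty=(-\infty,0]\times\{0\}$ and $\sigma_\infty=\sigma[\sk(2\pi z)^{-1/2}]$ for some $\sk\in\R$.
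\end{theorem}

We recall two classical facts \cite{Mu,We}, both of which can be checked by differentiation. First, if $u$ solves the Lam\'e system and $\sigma=\C e(u)$, then
\begin{equation}\label{eq:holo}
s=P+iQ:=\frac{\tr\sigma}2+\frac{2\mu i}{\kappa+1}(\p_1u_2-\p_2u_1),\qquad H:=\sigma_{22}-\sigma_{11}+2i\sigma_{12}+2ix_2s'
\end{equation}
are holomorphic, and $H=0$ if and only if $\sigma=\sigma[s]$. Second, if $\Phi=V+iU$ is holomorphic and $\Phi'=P+iQ$, then the displacement
\begin{equation}\label{eq:disp}
u[\Phi]:=\frac1{2\mu}\Big(\frac{\kappa-1}2V-x_2Q,\ \frac{\kappa+1}2U-x_2P\Big)
\end{equation}
solves the Lam\'e system, its stress is $\sigma[\Phi']$, and its function $s$ is $\Phi'$.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
In this proof we drop the index $\infty$ and set $d:=\dist(\cdot,K)$. By Corollary \ref{cor:dich}, $K$ contains no line and $D$ is connected. Since $\sigma$ is analytic in $D$, it vanishes on no open subset of $D$. By \eqref{eq:grad}, after subtracting constants and passing to a subsequence, $u_k\to u$ smoothly in $D$, and
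\begin{equation}\label{eq:sbound}
|s|+|\sigma|\le C|\nabla u|\le Cd^{-1/2}.
\end{equation}
We choose coordinates in which the segment lies on the \emph{axis} $\{x_2=0\}$ and is centered at $0$. We divide the proof into six steps.

{\it Step 1: $\sigma=\sigma[s]$ in $D$.} By Proposition \ref{prop:ligament}, $K\cap B_{2t}$ is convex for some $t>0$. So we may assume that the upper half of $B_{2t}$ lies in $D$. At a point of the upper half of $B_t$, the quantity $x_2^2|s'|^2=x_2^2|\nabla P|^2$ is controlled by the mean of $P^2$ on the disk of radius $x_2/2$ around it. Hence, for $t$ small, \eqref{eq:layer} gives
$$
\int_{B_t\cap\{0<x_2<\delta\}}|H|^2\,dx\le C\delta^2,\qquad\text{so that}\qquad\frac1\delta\int_{B_t\cap\{0<x_2<\delta\}}|H|\,dx\to0\quad\text{as }\delta\to0 .
$$
A cutoff argument shows that $H\chi_{\{x_2>0\}}$ is weakly holomorphic in $B_t$, and therefore zero. Since $D$ is connected, $H=0$ in $D$.

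{\it Step 2: a flux identity.} By \eqref{eq:limit} there are $q,\tilde q\in H^1_{\rm loc}(\R^2)$ with
$$
\nabla q=(-\sigma_{12},\sigma_{11}),\qquad\nabla\tilde q=(\sigma_{22},-\sigma_{12}).
$$
They are continuous by Morrey's lemma. By Step 1 we can normalize $q$ so that $q=x_2P$ in $D$. We extend $P$ to $\{x_2\ne0\}$ as $q/x_2$. From $\Div\sigma=0$ we get $\Delta q=\p_2\tr\sigma=2\p_2(P\chi_D)$, while $\Delta q=x_2\Delta P+2\p_2P$. Hence, as distributions in $\{x_2\ne0\}$,
\begin{equation}\label{eq:P}
x_2\Delta P=-2\,\p_2(P\chi_K).
\end{equation}
Equivalently, the field $X:=\nabla P+2x_2^{-1}P\chi_K{\bf e_2}$ satisfies
\begin{equation}\label{eq:flux}
\Div X=-\frac{2q}{x_2^3}\,\chi_K,\qquad X=(\p_2Q,-\p_1Q)\ \text{ in $D$},\qquad X=\frac q{x_2^2}\,{\bf e_2}\ \text{ in $\Int K$.}
\end{equation}

Let $Y$ be a component of $K$ with interior points. As $Y$ is convex, $q$ is constant on $Y$. We show that the constant is zero in two cases.

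If $Y$ meets the axis, the intersection is a closed interval different from the whole axis. An endpoint of it is a limit of points of $D$ on the axis, where $q=0$. So $q=0$ on $Y$.

If $Y$ is bounded and does not meet the axis, surround it by Jordan curves in $D$ shrinking to $Y$, using (P1). The flux of $X$ through these curves is zero, because $Q$ is single-valued. By \eqref{eq:flux}, $\int_Yq\,x_2^{-3}\,dx=0$. So again $q=0$ on $Y$.

Let $Z$ be the union of the components with interior points on which $q\ne0$. There are at most two of them, and they are unbounded and disjoint from the axis. In the open set $O:=\{x_2\ne0\}\setminus Z$ we have $P\chi_K=0$ a.e. So $P$ is harmonic in $O$ by \eqref{eq:P}, and $\sigma$ is given there by the matrix in \eqref{eq:west}. By \eqref{eq:disp}, $\sigma$ is locally in $O$ the stress of a smooth displacement.

We deduce that $K\cap O=\emptyset$. One-point components in $O$ are excluded by Lemma \ref{lem:remove}. A nontrivial component meeting $O$ is not a half-plane, so it has a boundary point in $O$. A small disk around that point meets $D$ and contains a segment of $K$. By \eqref{eq:layer}, the smooth field $\sigma$ vanishes on the segment, and by \eqref{eq:west} so do $P$ and $\nabla P$. Then $P=0$ and $\sigma=0$ in the disk, which is impossible.

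{\it Step 3: $Z=\emptyset$.} Let $Y$ be a component of $Z$, say in $\{x_2>0\}$, with $q=q_0\ne0$ on $Y$. Its boundary is a convex curve whose two ends go to infinity, and $K=Y$ near each of its points. As $|\nabla Q|=|\nabla P|$, the function $Q$ is locally of class $H^1$ up to $\p Y$. By \eqref{eq:flux}, the normal component of $X$ does not jump across $\p Y$. So, for one of the two orientations,
\begin{equation}\label{eq:dQ}
dQ=q_0\,x_2^{-2}\,dx_1\qquad\text{along $\p Y$.}
\end{equation}

Let $p\in\p Y$ be far from the origin, with an outer unit normal $\nu$. Then $d(p+t\nu)=t$ for $0<t\le p_2/4$. Indeed, the rest of $K$ consists of a subset of the axis and at most one more component, which by Proposition \ref{prop:comp} goes to infinity in the opposite direction. By \eqref{eq:west} and \eqref{eq:sbound}, $|s'|\le C|\sigma|/x_2\le Ct^{-1/2}/p_2$ at $p+t\nu$. We integrate in $t$ and use \eqref{eq:sbound} at $t=p_2/4$. This gives
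$$
|P|+|Q|\le Cx_2^{-1/2}\qquad\text{on $\p Y$, far from the origin.}
$$
Since $P=q_0/x_2$ on $\p Y$, the height $x_2$ is bounded away from zero there, and so $Q$ is bounded.

Along each end of $\p Y$ both coordinates are eventually monotone. If $x_2$ were bounded along an end, then $Q$ would be unbounded by \eqref{eq:dQ}. Hence $x_2\to\infty$ and $Q\to0$ along both ends, and \eqref{eq:dQ} yields $\int_{\p Y}x_2^{-2}\,dx_1=0$. But integration over the vertical sections of $Y$ shows that this integral equals $\pm2\int_Yx_2^{-3}\,dx\ne0$. This contradiction proves that $K$ lies on the axis, which we identify with $\R$.

{\it Step 4: the opening has a sign.} Define $\Phi=V+iU$ in $D$ by solving $u=u[\Phi]$ for $V$ and $U$, with $P$ and $Q$ as in \eqref{eq:holo}. If $\Phi_0$ is a local primitive of $s$, then $u$ and $u[\Phi_0]$ have the same strain and the same rotation. So $\Phi$ is holomorphic and $\Phi'=s$. By \eqref{eq:sbound}, $|\Phi'|\le C|x_2|^{-1/2}$. Hence $\Phi$ is $\frac12$-H\"older continuous up to the boundary in each half-plane.

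By \eqref{eq:west}, $\tilde q-V-x_2Q$ is constant in $D$. So $V$ is continuous across the axis. Its odd part in $x_2$ is harmonic in the upper half-plane, vanishes on the axis and grows sublinearly, and is therefore zero. Thus $V$ is even, and after adding a constant to $u$ we may assume that $U$ is odd.

Set $g:=U(\cdot,0^+)$. This function is continuous and vanishes on $\R\setminus K$, so $\{g\ne0\}$ lies in the interior of $K$ relative to $\R$. Since $\p_1V=P$, \eqref{eq:layer} implies that $V$ is constant on each interval of $K$. By reflection, the continuous function $\tilde U(x):=U(x_1,|x_2|)$ is harmonic across the interior of these intervals.

Consequently the positive and negative parts $\tilde U^\pm$ are subharmonic in $\R^2$ and of size $O(|x|^{1/2})$ at infinity. Consider disks of radius $r$ centered at a point of $\R\setminus K$. By the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, the product $r^{-4}\int|\nabla\tilde U^+|^2\int|\nabla\tilde U^-|^2$ of integrals over these disks is nondecreasing in $r$. It is $O(r^{-2})$ by Caccioppoli's inequality. So one of $\tilde U^\pm$ vanishes identically. Changing the sign of all displacements if necessary, we assume that $\tilde U\ge0$. Note that $\tilde U$ is the Poisson integral of $g$.

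{\it Step 5: $K$ has no bounded component.} Otherwise there are $b_1<b_2$ in $\R\setminus K$ such that $K^\inn:=K\cap(b_1,b_2)$ is nonempty. Set $g^\inn:=g\chi_{(b_1,b_2)}$, $g^\out:=g-g^\inn$, and
$$
\Phi^\inn(z):=\frac1\pi\int\frac{g^\inn(t)}{t-z}\,dt,\qquad u^\inn:=u[\Phi^\inn],\qquad u^\out:=u[\Phi-\Phi^\inn].
$$
Then $u=u^\inn+u^\out$. The field $u^\inn$ is smooth outside $K^\inn$, with $\nabla^ju^\inn=O(|x|^{-1-j})$ at infinity. Let $B$ be the disk with diameter $[b_1,b_2]$. By reflection, $u^\out$ is smooth near $\cl B$. In particular $u^\inn$ has finite elastic energy.

Neither $g^\inn$ nor $g^\out$ vanishes identically. In the first case we would contradict Lemma \ref{lem:remove}. In the second, the nonnegative subharmonic function $\tilde U$ would tend to zero at infinity, so that $\sigma=0$.

For small $a\in\R$ set $v_a:=u^\inn(\cdot-a{\bf e_1})-u^\inn$. Take $\zeta\in C_c^\infty(B)$ equal to $1$ near $K^\inn$, and $\eta\in C_c^\infty(\R^2)$ equal to $1$ on $B$. We translate $K_k\cap B$ by $a{\bf e_1}$, keep the rest of $K_k$, and use the displacement
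$$
\zeta\big[(u_k-u^\out)(\cdot-a{\bf e_1})+u^\out\big]+(1-\zeta)\big[u_k+\eta v_a\big].
$$
The surface energy does not change. Near the new crack set the displacement is $u_k$, or its translate, plus a fixed smooth field. So in the difference of the elastic energies the terms quadratic in $e(u_k)$ cancel near $K$, and the linear terms converge because $\sigma_k\rightharpoonup\sigma$. Elsewhere the convergence is smooth. Since $|K|=0$, \eqref{eq:min} gives in the limit
$$
\int\big(2\sigma:e(\eta v_a)+\C e(\eta v_a):e(\eta v_a)\big)\,dx\ge0 .
$$
Let $\eta\to1$, which is allowed by \eqref{eq:limit} and the decay of $u^\inn$. The energy of $u^\inn$ is invariant under translations, so we are left with
\begin{equation}\label{eq:I}
\mathcal I(a)\ge\mathcal I(0),\qquad\text{where}\quad\mathcal I(a):=\int\C e(u^\out):e(u^\inn)(\cdot-a{\bf e_1})\,dx .
\end{equation}

The stress $\C e(u^\out)$ is divergence free in $\R^2$. By \eqref{eq:west}, its $22$-entry at $t\in(b_1,b_2)$ is $\frac1\pi\int g^\out(t')(t-t')^{-2}\,dt'$. By \eqref{eq:disp}, the jump of $u^\inn$ across the axis is $\frac{\kappa+1}{2\mu}g^\inn{\bf e_2}$. Integrating by parts in the two half-planes, we find
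$$
\mathcal I(a)=-\frac{\kappa+1}{2\pi\mu}\iint\frac{g^\inn(t)\,g^\out(t')}{(t+a-t')^2}\,dt\,dt' .
$$
The functions $g^\inn$ and $g^\out$ are nonnegative and not identically zero, and their supports are at positive distance. So $\mathcal I$ is strictly concave near $0$, which contradicts \eqref{eq:I}.

{\it Step 6: conclusion.} The set $K$ consists of one or two half-lines. If there are two, then $\tilde U$ is positive and harmonic outside the segment between them and vanishes on it. So it is a multiple of the Green function with pole at infinity. Then $P=\p_2U$ behaves like a nonzero multiple of $|x_2|/|x|^2$ and is not square integrable. This contradicts Proposition \ref{prop:comp}.

So we may assume that $K=(-\infty,0]$. Then $\tilde U$ is positive and harmonic outside $[0,\infty)$ and vanishes there. Hence $U$ is a multiple of $\Im\sqrt z$, and $s$ is a real multiple of $z^{-1/2}$.
\end{proof}

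\section{Regularity}\label{sec:reg}

In this section we prove Theorems \ref{thm:reg}, \ref{thm:tip} and \ref{thm:fin}. We start with a standard bootstrap for flat faces.

\begin{lemma}\label{lem:C11}
There is $\epsilon_0>0$ with the following property. Suppose that near $0\in\Omega$ the set $K$ equals $\{x_2\le f_+(x_1)\}$ or $\{f_-(x_1)\le x_2\le f_+(x_1)\}$, where $f_-\le f_+$ are $\epsilon_0$-Lipschitz and vanish at $0$. Then $f_\pm$ are $C^{1,1}$ near $0$.
\end{lemma}

\begin{proof}
We treat the second case, the first being simpler. On each side of $K$, the function $u$ is of class $H^1$ up to the boundary by Korn's inequality, and solves the Lam\'e system with zero traction. After flattening the boundary, the coefficients differ from $\C$ by $O(\epsilon_0)$. Comparison with the constant-coefficient problem in half-disks and Campanato's iteration \cite{Gi} give, if $\epsilon_0$ is small,
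\begin{equation}\label{eq:decay}
\int_{D\cap B_r(x)}|\nabla u|^2\,dx\le Cr^{3/2}\qquad\text{for $x$ near $0$ and small $r$.}
\end{equation}

On a small interval $I$ of length $r$, replace $f_\pm$ by their chords $f_\pm+g_\pm$, which are still ordered. Transport $u$ on the upper side by
$$
\Psi(x):=\Big(x_1,\ x_2+g_+(x_1)\Big(1-\frac{x_2-f_+(x_1)}r\Big)^+\Big),
$$
with $g_+=0$ outside $I$, and similarly on the lower side. We have $|\nabla\Psi-{\rm Id}|\le C(|g_\pm'|+|g_\pm|/r)\le C\epsilon_0$. By (H1) and \eqref{eq:min},
\begin{equation}\label{eq:chord}
c\sum_\pm\int_I|g_\pm'|^2\,dx_1\le C\int_D|\nabla\Psi-{\rm Id}|\,|\nabla u|^2\,dx+\Lambda r\sum_\pm\int_I|g_\pm'|\,dx_1 .
\end{equation}
Note that $-g_\pm'$ is the deviation of $f_\pm'$ from its mean on $I$. By \eqref{eq:decay} the right-hand side is at most $Cr^{3/2}$, so $f_\pm\in C^{1,1/4}$. Schauder estimates then show that $\nabla u$ is bounded near $0$. Now the right-hand side of \eqref{eq:chord} is at most $Cr\sum_\pm\int_I|g_\pm'|$. Hence $\int_I|g_\pm'|^2\le Cr^3$, and $f_\pm'$ are Lipschitz by Campanato's criterion.
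\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:reg} and \ref{thm:tip}]
Let $x\in\p K$ belong to a nontrivial component, and choose $B_0$ centered at $x$. The piece $\Gamma$ containing $x$ is nontrivial, by (P1). By Proposition \ref{prop:reach} and Theorem \ref{thm:RZ}, the sets $(\Gamma-x)/r$ converge as $r\to0$ to a cone $T$. This cone is a half-plane, a line, a half-line or a sector of opening less than $\pi$.

Consider any blow-up limit with centers $z_k=x$, and let $\Gamma_k$ be the rescalings of $\Gamma$. By Proposition \ref{prop:ligament}, $T$ is a component of $K_\infty$. If $T$ contains a line, then $K_\infty=T$ by Corollary \ref{cor:dich}. In Steps 1 and 2 we assume that it does not, so that $D_\infty$ is connected. Let $\tau_\pm$ be the unit directions of the two rays bounding $T$.

{\it Step 1: balance of forces.} If $\sigma_\infty\ne0$, then $K_\infty=T$ by Theorem \ref{thm:rigid}. If $\sigma_\infty=0$, then $K_\infty$ has at most one other component, by Lemma \ref{lem:remove} and Proposition \ref{prop:comp}. So in both cases, after multiplying the radii $r_k$ by a constant, $K_\infty=T$ in $B_3$. By Proposition \ref{prop:ligament} and compactness, $K_k=\Gamma_k$ in the annulus $G:=B_2\setminus\cl{B_1}$ for large $k$.

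By Theorem \ref{thm:RZ}, $D_k\cap G$ is bounded in $G$ by two Lipschitz graphs over the rays, whose slopes tend to zero uniformly. By \eqref{eq:grad} and Korn's inequality, along a subsequence $\chi_{D_k}\nabla u_k$ converges weakly in $L^2(G)$ to $\chi_{D_\infty}\nabla u_\infty$, where $u_\infty$ is the limit of $u_k$ up to constants. By \eqref{eq:layer}, $\sigma_k\to\sigma_\infty$ strongly in $L^2(G)$.

Let $\zeta\in C_c^\infty(B_2)$ be radial and equal to $1$ near $\cl{B_1}$, and let $a\in\R^2$. Transport $(K_k,u_k)$ by ${\rm id}+t\zeta a$. By \eqref{eq:min}, the derivative of the energy at $t=0$ is $O(\Lambda r_k)$. Set $\psi(\tau):=\varphi(-\tau_2,\tau_1)$. A face $\gamma$, parametrized outwards, contributes $\int\nabla\psi(\gamma')\cdot a\,(\zeta\circ\gamma)'$ to this derivative, and this tends to $-\nabla\psi(\tau_\pm)\cdot a$. Letting $k\to\infty$ we obtain
\begin{equation}\label{eq:J}
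\int_{D_\infty}\big(W(\sigma_\infty)\,\p_a\zeta-2\,\sigma_\infty\nabla\zeta\cdot\p_au_\infty\big)\,dx=\big(\nabla\psi(\tau_+)+\nabla\psi(\tau_-)\big)\cdot a .
\end{equation}

{\it Step 2: identification of the limit.} If $\sigma_\infty=0$, then \eqref{eq:J} gives $\nabla\psi(\tau_+)=\nabla\psi(-\tau_-)$. By (H1), $\tau_+=-\tau_-$, which we have excluded. So Theorem \ref{thm:rigid} applies: in suitable coordinates $K_\infty=T=(-\infty,0]\times\{0\}$ and $\sigma_\infty=\sigma[\sk(2\pi z)^{-1/2}]$.

The left-hand side of \eqref{eq:J} is $-2J\cdot a$, where $J$ is the vector $J$-integral of the energy density $W/2$ over a circle. For the opening mode, symmetry and Irwin's formula \cite{Ri} give $J=\frac{\kappa+1}{8\mu}\sk^2{\bf e_1}$. The right-hand side is $-2\nabla\psi({\bf e_1})\cdot a$. Hence $\nabla\psi({\bf e_1})=\frac{\kappa+1}{8\mu}\sk^2{\bf e_1}$, which is \eqref{eq:griffith}.

This determines $\sk\ne0$ up to its sign. The sign is the same for all sequences, because $r\mapsto\sqrt r\,\tr\sigma(x+r{\bf e_1})$ is continuous for small $r>0$. So the rescaled stresses converge as $r\to0$. The convergence is strong in $L^2_{\rm loc}$ by \eqref{eq:layer} and \eqref{eq:dens}.

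{\it Step 3: $K=\Gamma$ near $x$.} We have shown that $K_\infty=T$ for every blow-up limit centered at $x$, and that $T$ is not a sector. Suppose that $y_k\in K\setminus\Gamma$ and $y_k\to x$, and blow up with $r_k=|y_k-x|$. The rescaled points accumulate at a point of $T\setminus\{0\}$. Near that point $K_k\subset\Gamma_k$ by Proposition \ref{prop:ligament}, a contradiction.

{\it Step 4: conclusion.} If $T$ is a half-plane or a line, then by Theorem \ref{thm:RZ} and Step 3 we can apply Lemma \ref{lem:C11}, after a rotation. So $x$ is a one-sided point or a crack point. If $T$ is a half-line, then near $x$ the set $K$ has the third form in Theorem \ref{thm:RZ}. At all other points of $\p K$ near $x$, Lemma \ref{lem:C11} applies. So $x$ is a tip, and Step 2 proves Theorem \ref{thm:tip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
By a covering argument we may assume that $F\subset B_0$. By Theorem \ref{thm:reg}, every nontrivial component is open in $K$. So $K^*$ is closed in $\Omega$.

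{\it Step 1: large components.} For each $\epsilon>0$, only finitely many components of diameter at least $\epsilon$ meet $F$. Otherwise infinitely many of them would contain pieces that meet $F$ and have diameters bounded below. A subsequence of these pieces would converge to a nontrivial continuum in $K$. The component containing it would not be open in $K$.

{\it Step 2: small components.} Sufficiently small components meeting $F$ are pieces. We claim that there is $\delta>0$ such that the nontrivial ones with $\diam\Gamma\le\delta$ have width at least $\delta\diam\Gamma$. Otherwise, blow up along counterexamples $\Gamma_k$, with $z_k\in\Gamma_k\cap F$ and $r_k=\diam\Gamma_k$. The rescaled pieces converge to a segment, which is a component of $K_\infty$ by Proposition \ref{prop:ligament}. If $\sigma_\infty\ne0$, this contradicts Theorem \ref{thm:rigid}. If $\sigma_\infty=0$, it contradicts Lemma \ref{lem:remove}.

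Let $\Gamma$ be such a piece, and let $T$ be its tangent cone at $a\in\Gamma$. Letting $\theta\to0$ in \eqref{eq:almostconvex}, we find $\dist(b-a,T)\le|b-a|^2/\rho$ for all $b\in\Gamma$. If $a$ is a crack point or a tip, the width of $\Gamma$ is therefore at most $2(\diam\Gamma)^2/\rho$. So if $\diam\Gamma<\delta\rho/2$, all boundary points of $\Gamma$ are one-sided. Moreover, the nearest point projection retracts the convex hull of $\Gamma$ onto $\Gamma$. Hence $\Gamma$ is the closure of a $C^{1,1}$ Jordan domain. With Step 1 this proves the first assertion.

The tips in $F$ lie in finitely many components, so an accumulation point of tips would lie in one of them. This is excluded by Theorem \ref{thm:reg}.

{\it Step 3: $\cH^1(K^*)=0$.} At $\cH^1$-a.e.\ $x\in\p K\cap B_0$ the set $\p K$ has an approximate tangent line. Every blow-up limit centered at such a point contains this line. By Proposition \ref{prop:ligament}, a neighborhood of $x$ in $K$ lies in a single piece. This piece is nontrivial by \eqref{eq:KPdens}, so $x\notin K^*$.
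\end{proof}

\appendix
\section{ }

We gather here the known results used above.

\subsection{Crofton's formula}
Parametrize the lines as $\{x_1\cos\theta+x_2\sin\theta=t\}$, with $\theta\in[0,\pi)$ and $t\in\R$, and set $d\omega:=\frac12(h+h'')(\theta)\,d\theta\,dt$. With $\xi_\theta:=(-\sin\theta,\cos\theta)$, integration by parts gives $\varphi(\nu)=\frac12\int_0^\pi|\nu\cdot\xi_\theta|\,(h+h'')\,d\theta$. So, by the area formula, for every rectifiable set $M$ and every Borel function $f\ge0$,
\begin{equation}\label{eq:crofton}
\int_Mf\,\varphi(\nu_M)\,d\cH^1=\int\sum_{x\in\ell\cap M}f(x)\,d\omega(\ell).
\end{equation}
By (H1), $\omega$ is comparable to $d\theta\,dt$. For the latter measure, the lines meeting a compact convex set have measure equal to its perimeter, a segment being counted twice. Therefore
\begin{equation}\label{eq:rhombus}
\omega\big(\cL(R(I,\delta))\setminus\cL(I)\big)\le\frac{C\delta^2}{\cH^1(I)} .
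\end{equation}

\subsection{Sets of positive reach}
A closed set $\Gamma$ has reach at least $\rho$ if every $p$ with $\delta:=\dist(p,\Gamma)<\rho$ has a unique nearest point $p'\in\Gamma$. Then $p\mapsto p'$ is continuous, and $(x-p')\cdot(p-p')\le\delta|x-p'|^2/(2\rho)$ for all $x\in\Gamma$ \cite[Theorem 4.8]{Fe}. Let $a,b\in\Gamma$ with $|a-b|\le\rho$, let $\theta\in[0,1]$ and take $p=(1-\theta)a+\theta b$. Averaging the inequalities for $x=a$ and $x=b$ gives $2\rho\delta\le\delta^2+\theta(1-\theta)|a-b|^2$. Hence
\begin{equation}\label{eq:almostconvex}
\dist\big((1-\theta)a+\theta b,\Gamma\big)\le\frac{\theta(1-\theta)|a-b|^2}\rho .
\end{equation}
A function $f$ is semiconcave if $f(t)-Ct^2$ is concave for some $C$. The derivative of a Lipschitz semiconcave function has one-sided limits everywhere.

\begin{theorem}[{\cite[Section 6]{RZ}}]\label{thm:RZ}
Let $\Gamma\subset\R^2$ have positive reach, and let $x\in\Gamma$ be neither interior nor isolated. In suitable orthonormal coordinates centered at $x$, the set $\Gamma$ coincides near $x$ with one of
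$$
\{x_2\le f_+(x_1)\},\qquad\{f_-(x_1)\le x_2\le f_+(x_1)\},\qquad\{x_1\le0,\ f_-(x_1)\le x_2\le f_+(x_1)\}.
$$
Here $f_+$ and $-f_-$ are Lipschitz and semiconcave, and vanish at $0$. In the last two cases $f_-\le f_+$ and $f_\pm'(0)=0$.
\end{theorem}

\subsection{Plane topology}
The following facts can be found in \cite{Ne,Wh}.
\begin{itemize}
\item[(P1)] (Zoretti) Let $Y$ be a component of a compact set $X\subset\R^2$. Every neighborhood of $Y$ contains a Jordan curve that encloses $Y$ and is disjoint from $X$. The curve can be taken polygonal.
\item[(P2)] If a closed subset of the sphere, or of a closed disk, separates two points, then so does one of its components.
\item[(P3)] (Janiszewski) If two closed subsets of the sphere have connected intersection and neither separates two given points, then their union does not separate them.
\item[(P4)] The complementary domains of a continuum in the sphere are simply connected and have connected boundary. A cross-cut divides such a domain into two domains, one on each of its sides.
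\end{itemize}
Finally, a continuum of finite $\cH^1$-measure is rectifiable \cite[Theorem 3.14]{Fa}.

\end{document}
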